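\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introA}{Theorem \ref{t:main}}
\newtheorem*{introB}{Theorem \ref{t:fix}}
\newtheorem*{introC}{Theorem \ref{t:torsion}}
\newtheorem*{introD}{Theorem \ref{t:wp}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}

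\title{A Weil--Petersson space for $\mathrm{Out}(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an action of $\Out(F_n)$ on a complete CAT(0) space in which a subgroup fixes a point if and only if it is virtually generated by commuting Dehn twists. The fixed set of a Dehn twist is the product of the spaces attached to its vertex groups. Translation lengths bound the $L^2$-torsion of free-by-cyclic groups. We use this to show that the space contains a quasi-isometrically embedded copy of the Weil--Petersson Teichm\"uller space of every orientable punctured surface with fundamental group $F_n$.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about arithmetic groups and mapping class groups comes from their actions on nonpositively curved spaces. For $\Out(F_n)$, most results about such actions are obstructions. When $n\ge4$, Gersten \cite{Ge} showed that $\Out(F_n)$ does not embed in a CAT(0) group, and Bridson \cite{Bri} showed that Nielsen automorphisms are elliptic in every semisimple action on a complete CAT(0) space. Rodenhausen and Wade \cite{RW} described the centralisers of Dehn twists, and deduced that Nielsen automorphisms have translation length zero even when the action is not semisimple. Their finiteness theorem for centralisers has now been extended to all elements \cite{AGHW}. This paper is about the geometric side: we construct a CAT(0) action which is governed by the Dehn twists.

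A \emph{Dehn twist} of $F_n$ is obtained from a graph of groups with fundamental group $F_n$ by twisting along each edge by a central element of the edge group. It acts on each vertex group by a conjugation. Nielsen automorphisms are examples, and so are multitwists of punctured surfaces.

Our model is the action of a mapping class group $\Mod(\Sigma)$ on the Weil--Petersson completion of Teichm\"uller space. This is a complete CAT(0) space. A subgroup fixes a point exactly when it is virtually generated by commuting multitwists, and the fixed set of a multitwist is the product of the completed Teichm\"uller spaces of the complementary subsurfaces \cite{DW,Wo}. The translation length of a pseudo-Anosov map is comparable to the volume of its mapping torus \cite{Br2}.

It is not evident that $\Out(F_n)$ should have such an action. For $n\geq 3$ the group $\GL_n(\Z)$ has none: it is boundedly generated \cite{CK}, so it has a global fixed point as soon as the elementary matrices are elliptic. Pollicott and Sharp \cite{PS} proposed a thermodynamic version of the Weil--Petersson metric for graphs, but Aougab, Clay and Rieck \cite{ACR} proved that for $n\ge4$ the group $\Out(F_n)$ fixes a point in the completions of the resulting metrics on Outer space.

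For each $n\ge2$ we define a complete CAT(0) space $X(F_n)$, whose points are inner products on the first $L^2$-homology of $F_n$. The group $\Out(F_n)$ acts on it by isometries, and Outer space injects into it continuously and equivariantly (Proposition~\ref{p:cv}). Our main theorem is the following.

\begin{introA}
A subgroup of $\Out(F_n)$ fixes a point of $X(F_n)$ if and only if it has a finite index subgroup generated by finitely many commuting Dehn twists. In particular, the elliptic elements are exactly the roots of Dehn twists, and there is no global fixed point.
\end{introA}

The fixed sets have the same product structure as the strata of the Weil--Petersson completion.

\begin{introB}
Let $\phi\in\Out(F_n)$ be represented by an efficient Dehn twist on a graph of groups with vertex groups $G_v$. Then the fixed set of $\phi$ in $X(F_n)$ is isometric to $\prod_v X(G_v)$.
\end{introB}

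A finite index subgroup of the centraliser of $\phi$ acts on this product through the homomorphism to $\bigoplus_v\Out(G_v)$ in the exact sequence of \cite{RW}.

The role of volume is taken by the $L^2$-torsion $\rho^{(2)}(G_\phi)$ of the mapping torus $G_\phi=F_n\rtimes_\phi\Z$. We write $\|\phi\|$ for the translation length of $\phi$ on $X(F_n)$.

\begin{introC}
For every $\phi\in\Out(F_n)$ we have
\[0\le-\rho^{(2)}(G_\phi)\le \tfrac14\sqrt{n-1}\,\|\phi\|,\]
and $\|\phi\|=0$ if and only if $\rho^{(2)}(G_\phi)=0$.
\end{introC}

From this we deduce that the one space $X(F_n)$ coarsely extends the Weil--Petersson geometry of all the mapping class groups of orientable surfaces with fundamental group $F_n$.

\begin{introD}
Let $\Sigma$ be an orientable punctured surface with $\pi_1\Sigma\cong F_n$. Then the Teichm\"uller space of $\Sigma$, with the Weil--Petersson metric, has a coarsely $\Mod(\Sigma)$-equivariant quasi-isometric embedding into $X(F_n)$.
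\end{introD}

The space $X(F_n)$ is an infinite-dimensional period domain. The idea of sending a surface or a graph to an inner product on homology is classical; see \cite{Ji} for Outer space, and Nag--Sullivan \cite{NS} and McMullen \cite{Mc} for $L^2$ forms on the universal cover of a surface. Spaces of invariant inner products on $L^2$-homology appear in \cite{CFM}. Their nonpositive curvature is due to Andruchow--Larotonda \cite{AL}, and the complete version that we use is due to Bowen--Hayes--Lin \cite{BHL}. The closest earlier work on $\Out(F_n)$ known to us is that of Clay \cite{Cl1,Cl2}, who studied $L^2$-torsion through the action of train track maps on $\ell^2$-chains, and that of Malestein and Putman \cite{MP}, who used the homology of finite covers to show that quotients of $\Out(F_n)$ by powers of Nielsen automorphisms can have elements of infinite order.

We define the space in Section~\ref{s:space}. The coefficient ring is chosen so that infinite cyclic groups have no homology. A cyclic splitting of $F_n$ then splits the homology as a direct sum, which gives Theorem~\ref{t:fix} in Section~\ref{s:fix}. In Section~\ref{s:stab} we show that nothing else fixes a point, by proving that the chain carried by a long path without high powers has many large singular values. Section~\ref{s:trans} treats translation lengths and surfaces.

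Two limitations should be stated. The action is not semisimple for $n\ge3$ (Remark~\ref{r:par}), so it does not decide whether every semisimple action of $\Out(F_n)$ with $n\geq4$ has a global fixed point. Also, we prove that exponentially growing elements have unbounded orbits, but not that they all have positive translation length. By Theorem~\ref{t:torsion} the latter is equivalent to the non-vanishing of $L^2$-torsion conjectured by Clay \cite{Cl2}.

\section{Background}\label{s:back}

Throughout, $F$ is a free group of finite rank $n$, and $n\ge2$ unless we say otherwise. We write $|g|$ for word length and $\ad_u$ for the automorphism $g\mapsto ugu^{-1}$. When convenient we identify $u$ with $\ad_u$. A group acting on a complete CAT(0) space has a fixed point if and only if it has bounded orbits, and the translation length $\inf_x d(x,\phi x)$ of an isometry equals $\lim_k d(p,\phi^kp)/k$ for any point $p$; see \cite{BrH}.

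\subsection{Dehn twists}

We refer to \cite{CL} or \cite{RW} for the definition of an \emph{efficient} Dehn twist. We need only the following properties. Vertex groups are regarded as subgroups of $F$ by choosing lifts of the vertices to the Bass--Serre tree.

\begin{theorem}[{\cite[Propositions 6.4 and 7.2, Section 8]{CL}}]\label{t:CL}
Every Dehn twist $\phi\in\Out(F)$ has an efficient representative. Its edge groups are infinite cyclic and its vertex groups $G_v$ are free of finite rank at least two. For each vertex $v$ there is a representative $D_v\in\Aut(F)$ of $\phi$ such that the fixed subgroup of $D_v^k$ is $G_v$ for all $k\ge1$.
\end{theorem}

The case $k>1$ follows from the case $k=1$, as positive powers of efficient twists are efficient.

\subsection{Growth and free splittings}\label{s:split}

An element $\phi\in\Out(F)$ has \emph{polynomial} (respectively \emph{linear}) \emph{growth} if the length of the image of each conjugacy class under $\phi^k$ is bounded by a polynomial (respectively linear) function of $k$.

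A \emph{one-edge free splitting} is a decomposition $F=A*B$ with $A,B\neq1$, or an HNN decomposition $F=A*\langle t\rangle$ over the trivial group. Its Bass--Serre tree $S$ has an edge $e$ whose endpoints have stabilisers $A$ and $B$, respectively $A$ and $tAt^{-1}$. Let $\Aut_e$ be the group of automorphisms $\Phi$ such that $\Phi(A)=A$ and $\Phi(B)=B$, respectively $\Phi(A)=A$ and $\Phi(t)\in tA$. This group injects into $\Out(F)$. The action of $F$ on $S$ extends to $F\rtimes\Aut_e\le\Aut(F)$, without inversions, and $\Aut_e$ is the stabiliser of $e$.

\begin{theorem}\label{t:BFH} Let $K\le\Out(F)$.
\begin{enumerate}
\item Either $K$ contains a free group of rank two, or $K$ is finitely generated and virtually abelian \cite{BFH1,BFH2,BFH3}.
\item If $K$ is finitely generated and all of its elements have polynomial growth, then a finite index subgroup of $K$ lies in the image of $\Aut_e$ for some one-edge free splitting \cite{BFH2}.
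\item Every element of linear growth has a positive power which is a Dehn twist \cite{KLV}.
\end{enumerate}
\end{theorem}

\subsection{The coefficient ring}\label{s:ring}

Let $\cN$ be the group von Neumann algebra of $F$, with its trace $\tau$, and let $\mathcal U$ be the $*$-algebra of operators affiliated with $\cN$; see \cite{Lu}. We use the unnormalised trace on matrices. A matrix $Y$ over $\mathcal U$ with $m$ rows has generalised singular values $\mu_s(Y)$, which decrease in $s>0$ and vanish for $s\ge m$. They satisfy $\|Y\|_p^p=\int\mu_s(Y)^p\,ds$ and $\mu_s(Y^*)=\mu_s(Y)$, and by \cite[Lemma 2.5]{FK}
\[\mu_{2s}(Y+Z)\le\mu_s(Y)+\mu_s(Z),\qquad \mu_{2s}(YZ)\le\mu_s(Y)\mu_s(Z).\]
Put
\[\Lambda(Y)=\Big(\int_0^\infty\big(\log^+\mu_s(Y)\big)^2\,ds\Big)^{1/2}.\]
The inequalities above show that $\Lambda(Y+Z)$ and $\Lambda(YZ)$ are both at most $\sqrt2(\Lambda(Y)+\Lambda(Z))+\sqrt m\log2$. Hence
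\[\cB=\cB(F)=\{x\in\mathcal U:\Lambda(x)<\infty\}\]
is a $*$-algebra containing $\cN$.

A family of matrices of a fixed size is \emph{$\Lambda$-bounded} if $\Lambda$ is bounded on it. Sums, products and submatrices of $\Lambda$-bounded families are $\Lambda$-bounded. Automorphisms of $F$ extend to $\cB$ and preserve $\Lambda$. A subgroup $A\le F$ gives an inclusion $\cB(A)\subset\cB(F)$, which also preserves $\Lambda$.

The spectral measure of an element $g\neq1$ of $F$ is Haar measure on the circle, and $\log|1-z|$ is square integrable there. Thus:

\begin{lemma}\label{l:inv}
For $1\ne g\in F$ the element $1-g$ is invertible in $\cB$, and the family of all these inverses is $\Lambda$-bounded. \qed
\end{lemma}

The group $\GL_m(\cB)$ consists of the invertible matrices $Y$ over $\mathcal U$ with $\|\log|Y|\|_2<\infty$. Let $\cP_m$ be the set of positive elements of this group. These are the exponentials of the self-adjoint matrices with entries in $\ell^2(F)$.

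\begin{theorem}[{\cite[Theorem 1.2]{BHL}}]\label{t:BHL}
The formula $d(Q,Q')=\|\log(Q^{-1/2}Q'Q^{-1/2})\|_2$ makes $\cP_m$ a complete CAT(0) space. The group $\GL_m(\cB)$ acts on it isometrically by $Q\mapsto YQY^*$.
\end{theorem}

\section{The space of inner products}\label{s:space}

\subsection{The homology of $F$}

Let $I$ be the augmentation ideal of $\Z F$, and consider the left $\cB$-module $C=\cB\otimes_{\Z F}I$. For $g\in F$ put $[g]=1\otimes(g-1)$, so that $[gh]=[g]+g[h]$. If $a_1,\dots,a_n$ is a basis of $F$, then the $[a_i]$ form a basis of $C$, and the coordinates of $[g]$ are the Fox derivatives of $g$. We write elements of $C$ as row vectors. Whether a subset of $C$ is $\Lambda$-bounded does not depend on the basis.

Define $\partial\colon C\to\cB$ by $\partial(b\otimes y)=by$. Its kernel is
\[H=H(F)=H_1(F;\cB).\]
For $g\ne1$ put $r(g)=(1-g)^{-1}[g]$. Then $\partial r(g)=-1$. The $r(a_i)$ form a basis of $C$, so $H$ is free of rank $n-1$, with basis $r(a_i)-r(a_n)$ for $i<n$. From $[ugu^{-1}]=(1-ugu^{-1})[u]+u[g]$ we get
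\begin{equation}\label{e:r}
r(ugu^{-1})=[u]+u\,r(g).
\end{equation}

If $a,b\in F$ do not commute, then $\langle a,b\rangle$ is non-amenable, so the operator $(a-1)^*(a-1)+(b-1)^*(b-1)$ is invertible in $\cN$. Hence there is an element
\begin{equation}\label{e:z}
z=z_a[a]+z_b[b]\quad\text{with}\quad z_a,z_b\in\cN\quad\text{and}\quad\partial z=1.
\end{equation}

An automorphism $\Phi$ of $F$ acts on $C$ by $\Phi_*=\Phi\otimes\Phi$. We have $\Phi_*[g]=[\Phi g]$ and $\Phi_*(bx)=\Phi(b)\Phi_*x$, and $\Phi_*$ preserves $H$. For an inner automorphism,
\[(\ad_u)_*(b\otimes y)=ub\otimes yu^{-1}=u(b\otimes y)+uby\,[u^{-1}].\]
Therefore
\begin{equation}\label{e:inner}
(\ad_u)_*x=ux\quad\text{for all }x\in H.
\end{equation}

\subsection{The action of $\Out(F)$}

\begin{definition}
An \emph{inner product} on $H$ is a map $q\colon H\times H\to\cB$ which is $\cB$-linear in the first variable, satisfies $q(y,x)=q(x,y)^*$, and has Gram matrix in $\cP_{n-1}$ with respect to a basis of $H$. We let $X(F)$ be the set of inner products, with the metric pulled back from $\cP_{n-1}$.
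\end{definition}

By Theorem~\ref{t:BHL} this does not depend on the basis, and $X(F)$ is a complete CAT(0) space. The group $\Aut(F)$ acts by
\[(\Phi q)(x,y)=\Phi\big(q(\Phi_*^{-1}x,\Phi_*^{-1}y)\big).\]
On Gram matrices this is a change of basis followed by a trace-preserving automorphism, so it is an isometry. Inner automorphisms act trivially by \eqref{e:inner}. We obtain an isometric action of $\Out(F)$ on $X(F)$.

\subsection{Marked graphs}

Let $\Gamma$ be a marked metric graph with edge lengths $\ell_e$ and universal cover $T$. The complex $\cB\otimes_{\Z F}C_*(T)$ computes $H_*(F;\cB)$, so $H$ is canonically its module of $1$-cycles. Explicitly, fix a vertex $o\in T$ and send $[g]$ to the chain of the segment $[o,go]$. A choice of one oriented lift of each edge $e$ of $\Gamma$ gives coordinates $x_e\in\cB$ for $x\in H$. The form
\[q_\Gamma(x,y)=\sum_e\ell_e\,x_ey_e^*\]
does not depend on the choice of lifts.

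\begin{proposition}\label{p:cv}
The map $\Gamma\mapsto q_\Gamma$ is a continuous $\Out(F)$-equivariant injection from unprojectivised Outer space to $X(F)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:inv} we have $H_0(F;\cB)=0$. So the boundary map is onto a free module, and $H$ is a direct summand of the $1$-chains. The Gram matrix of $q_\Gamma$ therefore has the form $YY^*$, where $Y$ has a right inverse over $\cB$. By polar decomposition $(YY^*)^{1/2}$ has a right inverse too, and being self-adjoint it is invertible. Thus $q_\Gamma\in X(F)$. Equivariance follows from naturality.

Take $z$ as in \eqref{e:z}, and put $x_g=[g]-(g-1)z\in H$. The number $\tau(q_\Gamma(x_g,x_g))^{1/2}$ is the weighted $\ell^2$-norm of the chain $x_g$. It differs from $d_T(o,go)^{1/2}$ by at most twice the norm of $z$. So the translation length of $g$ in $T$ is $\lim_k\tau(q_\Gamma(x_{g^k},x_{g^k}))/k$. Translation lengths determine $\Gamma$ \cite{CM}, so the map is injective.

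It is enough to check continuity on the closure of each cone of Outer space. Suppose that $\Gamma_0$ is given by lengths on $\Gamma$ which vanish exactly on a forest, possibly empty. The formula above then gives $q_{\Gamma_0}$. The coordinates of a cycle on the forest are fixed $\Z F$-linear combinations of its other coordinates, so $\sum_ex_ey_e^*$ is dominated by a multiple of $q_{\Gamma_0}$. Hence for any $\epsilon>0$ we have $(1-\epsilon)q_{\Gamma_0}\le q_\Gamma\le(1+\epsilon)q_{\Gamma_0}$ for all nearby lengths.
\end{proof}

\subsection{Displacement}

Let $p\in X(F)$ be given by the rose on $a_1,\dots,a_n$ with unit lengths. Choose a $p$-orthonormal basis of $H\subset C$, and let $V$ be the $(n-1)\times n$ matrix with these rows. As $VV^*=1$, the entries of $V$ lie in $\cN$. Let $J(\Phi)$ be the Fox Jacobian, whose rows are the $[\Phi a_i]$. The matrix of $\Phi_*$ on $H$ is
\[M(\Phi)=\Phi(V)J(\Phi)V^*.\]
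We have $M(\Phi\Psi)=\Phi(M(\Psi))M(\Phi)$, so $M(\Phi)$ is invertible over $\cN$, with inverse $\Phi(M(\Phi^{-1}))$. The Gram matrix of $\Phi^{-1}p$ is $\Phi^{-1}(M(\Phi)M(\Phi)^*)$. Thus
\begin{equation}\label{e:disp}
d(p,\Phi p)^2=\|\log(M(\Phi)M(\Phi)^*)\|_2^2=4\Lambda(M(\Phi))^2+4\Lambda(M(\Phi^{-1}))^2.
\end{equation}
If $x=yV\in H$ then $\Phi_*x=\Phi(y)M(\Phi)V$. We conclude:

\begin{lemma}\label{l:bdd}
A subgroup $L\le\Aut(F)$ has bounded orbits in $X(F)$ if and only if $\{\Phi_*x:\Phi\in L\}$ is $\Lambda$-bounded for every $x\in H$. \qed
\end{lemma}

\section{Fixed sets of Dehn twists}\label{s:fix}

Let $\phi$ be represented by an efficient Dehn twist on a graph of groups $\cG$. By Lemma~\ref{l:inv}, the edge groups of $\cG$ have no homology with coefficients in $\cB$, in any degree. The Mayer--Vietoris sequence of $\cG$ therefore gives an isomorphism
\[\bigoplus_vH_1(G_v;\cB)\longrightarrow H.\]
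If $b_1,\dots,b_m$ is a basis of $G_v$, then the elements $r(b_i)-r(b_m)$ form a basis of $H(G_v)$ over $\cB(G_v)$, and also a basis of $H_1(G_v;\cB)$ over $\cB$. So $H(G_v)$ is a subset of $H$, and the union of these bases is a basis of $H$.

Given inner products $q_v\in X(G_v)$, their \emph{orthogonal sum} is the inner product on $H$ whose Gram matrix in this basis is block diagonal, with blocks given by the $q_v$. The formula for the metric shows that this is an isometric embedding of $\prod_vX(G_v)$, with the $\ell^2$ product metric, into $X(F)$.

\begin{theorem}\label{t:fix}
Let $\phi\in\Out(F_n)$ be represented by an efficient Dehn twist on a graph of groups with vertex groups $G_v$. Then the fixed set of $\phi$ in $X(F_n)$ is isometric to $\prod_v X(G_v)$.
\end{theorem}

\begin{proof}
We show that the fixed points are the orthogonal sums. Choose a representative $D$ of $\phi$ and write $D=\ad_{u_v}D_v$, with $D_v$ as in Theorem~\ref{t:CL}. Since $D_v$ fixes $H(G_v)$ pointwise, \eqref{e:inner} gives $D_*x=u_vx$ for $x\in H(G_v)$. Let $U$ be the diagonal unitary matrix with entries $u_v$ in the block of $v$. An inner product with Gram matrix $Q$ is fixed if and only if $UQU^*=D(Q)$, or equivalently
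\[U(\log Q)U^*=D(\log Q).\]

Let $\xi\in\ell^2(F)$ be an entry in the $(v,w)$ block of $\log Q$. The condition says that $\xi$ is invariant under the permutation $g\mapsto u_v^{-1}D(g)u_w$ of $F$. Inside $\Aut(F)$ this permutation is $g\mapsto D_v\,g\,D_w^{-1}$. An invariant $\ell^2$ function is supported on the finite orbits. If $g$ has period $k$, then $D_v^k=gD_w^kg^{-1}$, and comparing fixed subgroups gives $G_v=gG_wg^{-1}$. A non-cyclic subgroup fixes at most one vertex of the Bass--Serre tree, so $v=w$ and $g\in G_v$. Conversely, when $v=w$ the permutation fixes $G_v$ pointwise.

Hence $Q$ is fixed if and only if $\log Q$ is block diagonal and the block of $v$ has entries in $\ell^2(G_v)$.
\end{proof}

\begin{remark}
Let $C^0(\phi)$ be the finite index subgroup of the centraliser which acts trivially on the underlying graph, as in \cite{RW}. For each $v$, an element of $C^0(\phi)$ has a representative $\Psi_v$ preserving $G_v$. It therefore preserves the summands of $H$, and sends the orthogonal sum of the $q_v$ to that of the $\Psi_vq_v$. So $C^0(\phi)$ acts on the fixed set through its homomorphism to $\bigoplus_v\Out(G_v)$.
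\end{remark}

\section{Subgroups with a fixed point}\label{s:stab}

\subsection{Aperiodic segments}

Let $F$ act cocompactly on a simplicial tree $T$ with trivial edge stabilisers, and write $\ell(g)$ for translation length. Let $\cE$ be a union of $m$ orbits of edges. For an oriented segment $\sigma$, let $|\sigma|_\cE$ be the number of its edges which lie in $\cE$, and let $c(\sigma)\in(\Z F)^m$ be the sum of these oriented edges. Then $\|c(\sigma)\|_2^2=|\sigma|_\cE$.

\begin{definition}
Let $P\ge2$ be an integer. A segment $\sigma$ is \emph{$P$-aperiodic} if no hyperbolic element $g\in F$ has an axis meeting $\sigma$ in a segment which contains an edge of $\cE$ and has length at least $P\ell(g)$.
\end{definition}

\begin{lemma}\label{l:four}
If $\sigma$ is $P$-aperiodic and $N=|\sigma|_\cE\ge1$, then $\|c(\sigma)\|_4^4\le8PN^2(1+\log N)$.
\end{lemma}

\begin{proof}
Put $x=c(\sigma)$. The coefficient of $g$ in $xx^*$ is $\langle x,gx\rangle$, whose absolute value is at most $|\sigma\cap g\sigma|_\cE$. So $\|x\|_4^4=\|xx^*\|_2^2$ is at most the number of triples $(g,e,e')$ such that $e,e',ge,ge'$ are $\cE$-edges of $\sigma$. An element of $F$ is determined by the image of one edge, so at most $N^2$ triples have $e=e'$.

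Number the $\cE$-edges of $\sigma$ in order as $e_1,\dots,e_N$. If $e\neq e'$, they span a segment $\alpha$ with $s=|\alpha|_\cE\ge2$. For each $s$ there are at most $2N$ such pairs. Suppose that two translates $\alpha'$ and $h\alpha'$ of $\alpha$ lie in $\sigma$ with the same direction, and that their first edges along $\sigma$ are $e_i$ and $e_{i+\delta}$, where $0<\delta\le s/P$. Then $h$ is hyperbolic, its axis contains $\alpha'\cup h\alpha'$, and $he_j=e_{j+\delta}$ for $i\le j<i+s$. Thus $h^Pe_i=e_{i+P\delta}$, contrary to aperiodicity.

It follows that $\sigma$ contains at most $2(PN/s+1)\le4PN/s$ translates of $\alpha$. The number of triples is at most $N^2+\sum_{s=2}^N8PN^2/s$.
\end{proof}

\begin{lemma}\label{l:PZ}
Let $y_k$ be row vectors over $\cN$. Suppose that there are numbers $N_k\to\infty$ and a constant $\kappa$ with $\|y_k\|_2^2\ge N_k$ and $\|y_k\|_4^4\le\kappa N_k^2(1+\log N_k)$. Then $\Lambda(y_k)\to\infty$. In particular, $\Lambda(c(\sigma_k))\to\infty$ for any sequence of $P$-aperiodic segments with $|\sigma_k|_\cE\to\infty$.
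\end{lemma}

\begin{proof}
Apply the Paley--Zygmund inequality to the spectral measure of $y_ky_k^*$. It shows that $[N_k/2,\infty)$ has measure at least $\|y_k\|_2^4/(4\|y_k\|_4^4)$. So for large $k$,
\[\Lambda(y_k)^2\ge\frac{(\log(N_k/2))^2}{16\kappa(1+\log N_k)}.\qedhere\]
\end{proof}

\begin{corollary}\label{c:cyclic}
If $U\le F$ and $\{[u]:u\in U\}$ is $\Lambda$-bounded, then $U$ is cyclic.
\end{corollary}

\begin{proof}
Otherwise we may assume that $U$ has rank two. Let $\Delta$ be the core of the corresponding cover of the rose, and let $m$ be its number of vertices. The hypothesis is invariant under conjugation, so we may assume that the basepoint lies in $\Delta$. Choose a maximal tree, and let $u_k\in U$ be longer and longer cube-free positive words in the associated basis, such as prefixes of the Thue--Morse word. The immersed path $\alpha_k$ in $\Delta$ representing $u_k$ contains no cube of a nontrivial closed path.

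Suppose that the image of $\alpha_k$ in the rose contains $w^{3m}$ for some $w\ne1$. Lifting $w$ defines a partial injection on the vertices of $\Delta$. So the lift of the initial $w^j$ is closed for some $1\le j\le m$, and by uniqueness of lifts $\alpha_k$ contains its cube. This is impossible. Hence the segments $[1,u_k]$ in the Cayley tree are $3m$-aperiodic, with $\cE$ the set of all edges, and $\Lambda([u_k])\to\infty$.
\end{proof}

\subsection{Exponential growth}

Suppose that $\phi$ does not have polynomial growth. After replacing $\phi$ by a power, it has a relative train track representative $f\colon\Gamma\to\Gamma$ with invariant subgraphs $\Gamma_{r-1}\subset\Gamma_r$, such that the set $\cE$ of edges of $\Gamma_r\smallsetminus\Gamma_{r-1}$ has a primitive transition matrix with Perron--Frobenius eigenvalue $\lambda>1$. We write $f^k_\#(\alpha)$ for the tightened image of a path. A \emph{$k$-tile} is a path $f^k_\#(e)$, where $e$ is an oriented edge of $\cE$. We use these standard facts; see \cite[Section 5]{BeH} and \cite[Section 3.1]{BFH1}.

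\begin{itemize}
\item[(T1)] A $k$-tile is an $r$-legal path in $\Gamma_r$ which begins and ends with edges of $\cE$. Its number of $\cE$-edges is comparable to $\lambda^k$. For large $k$ it crosses every edge of $\cE$.
\item[(T2)] If $\alpha\subset\Gamma_r$ is $r$-legal, then $f^k_\#(\alpha)$ is obtained, with no further cancellation, by replacing each $\cE$-edge by its $k$-tile and each maximal subpath $\beta\subset\Gamma_{r-1}$ by $f^k_\#(\beta)$.
\end{itemize}

We also write $\cE$ for the set of lifts of these edges to the universal cover $T$.

\begin{lemma}\label{l:tiles}
There exists $P$ such that every lift of every tile is $P$-aperiodic.
\end{lemma}

\begin{proof}
Otherwise, for arbitrarily large $P$ some tile contains $w^P$, where $w$ is a closed path crossing $\cE$. Let $j$ be maximal such that every $j$-tile has at most $|w^P|_\cE/2$ edges in $\cE$. By (T2) the given tile is made of $j$-tiles and paths in $\Gamma_{r-1}$. So $w^P$ contains a $j$-tile $\sigma$, and $|\sigma|_\cE$ is comparable to $P|w|_\cE$ by (T1).

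Replace $w$ by the root of a cyclic permutation, and pass to a subsequence. We obtain an edge $e$, tiles $\sigma_i=f^{j_i}_\#(e)$, and cyclically reduced closed paths $w_i$ which are not proper powers, such that $\sigma_i$ is an initial segment of $w_i^\infty$ and $|\sigma_i|_\cE/|w_i|_\cE\to\infty$. In particular $j_i\to\infty$. We may assume that $\sigma_1$ begins with $w_1w_1e$.

Take $i$ large and put $u=f_\#^{j_i-j_1}(w_1)$. By (T2), $\sigma_i$ begins with $uu$. Now $|u|_\cE$ is comparable to $\lambda^{j_i}$, while $|w_i|_\cE=o(\lambda^{j_i})$, so the initial segment $u$ is longer than $w_i$. The word $uu$ has as periods the lengths of both $u$ and $w_i$. By the Fine--Wilf theorem, $u$ is a proper power. But $u$ represents the image of the conjugacy class of $w_1$ under an automorphism, and $w_1$ is not a proper power.
\end{proof}

\begin{proposition}\label{p:exp}
If $\phi\in\Out(F)$ has bounded orbits in $X(F)$, then $\phi$ has polynomial growth.
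\end{proposition}

\begin{proof}
Suppose not, and take $f$ as above. Some tile crosses an edge of $\cE$ twice in the same direction. The subpath $\alpha$ from the start of the first crossing to the start of the second is a loop, all of whose positive powers are $r$-legal. The component of $\Gamma_r$ containing $\cE$ is $f$-invariant and contains $\alpha$. Its fundamental group is not cyclic, since $\alpha$ grows and $f$ cannot send the generator of a cyclic free factor to a proper power. Base the fundamental group at the start of $\alpha$. Let $a\in F$ be represented by $\alpha$, and let $b$ be represented by a loop in $\Gamma_r$ and not commute with $a$. Take $z$ as in \eqref{e:z}, and for $m\geq1$ put
\[x=[a^m]-(a^m-1)z\in H.\]

Choose a lift $\tilde f$ of $f$, with $\tilde fg=\Phi(g)\tilde f$. Its chain map induces $\Phi_*$ on $H$. Let $c_k(g)$ be the $\cE$-part of the image of the chain $[o,go]$ under $\tilde f^k$. The $\cE$-part of the cycle $\Phi_*^kx$ is
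\[y_k=c_k(a^m)-\Phi^k\big((a^m-1)z_a\big)\,c_k(a)-\Phi^k\big((a^m-1)z_b\big)\,c_k(b).\]
The two coefficients are bounded in operator norm, independently of $k$ and $m$. Each of $c_k(a)$, $c_k(b)$ and $c_k(a^m)$ is a sum of chains of lifted $k$-tiles, and the number of summands does not depend on $k$. By (T2), $\|c_k(a^m)\|_2^2=m|f^k_\#(\alpha)|_\cE$. Hence
\[\|y_k\|_2\ge(\kappa_1\sqrt m-\kappa_2)\lambda^{k/2},\]
where $\kappa_1,\kappa_2>0$ are independent of $k$ and $m$. Fix $m$ so large that $\|y_k\|_2^2\ge\lambda^k$. By Lemmas~\ref{l:four} and~\ref{l:tiles} and the triangle inequality, $\|y_k\|_4^4=O(k\lambda^{2k})$. Lemma~\ref{l:PZ} gives $\Lambda(y_k)\to\infty$. As $y_k$ is the image of $\Phi_*^kx$ under a fixed linear map, this contradicts Lemma~\ref{l:bdd}.
\end{proof}

\subsection{Lifting to $\Aut(F)$}

We treat polynomial growth by induction on the rank. For this it is better to work with automorphisms.

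\begin{definition}
A subgroup $L\le\Aut(F)$ is \emph{tame} if $\{[\Phi g]:\Phi\in L\}$ is $\Lambda$-bounded for every $g\in F$.
\end{definition}

A tame subgroup has bounded orbits in $X(F)$, by Lemma~\ref{l:bdd}. If a tame subgroup preserves a free factor $A$, then its image in $\Aut(A)$ is tame, as one sees by extending a basis of $A$ to a basis of $F$. By Lemma~\ref{l:inv}, a family of vectors $[g]$ with $g\neq1$ is $\Lambda$-bounded if and only if the family of vectors $r(g)$ is. So \eqref{e:r} gives:

\begin{lemma}\label{l:conj}
Let $g_i,u_i\in F$ with $g_i\ne1$. If the families $[g_i]$ and $[u_ig_iu_i^{-1}]$ are $\Lambda$-bounded, then so is the family $[u_i]$. \qed
\end{lemma}

\begin{lemma}\label{l:lift}
Fix a one-edge free splitting. If $L\le\Aut_e$ has bounded orbits in $X(F)$, then $L$ is tame.
\end{lemma}

\begin{proof}
Use a basis adapted to the splitting. All families below are indexed by $\Phi\in L$.

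Suppose that $F=A*B$, and take nontrivial $a\in A$ and $b\in B$. The family $\Phi_*(r(a)-r(b))=r(\Phi a)-r(\Phi b)$ is $\Lambda$-bounded by Lemma~\ref{l:bdd}. The two terms occupy disjoint sets of coordinates, so each is $\Lambda$-bounded.

Suppose that $F=A*\langle t\rangle$, and write $\Phi(t)=tu$ with $u=u_\Phi\in A$. For $1\ne a\in A$ the family
\[\Phi_*\big(r(tat^{-1})-r(a)\big)-[t]=t\,r\big(u\Phi(a)u^{-1}\big)-r(\Phi a)\]
is $\Lambda$-bounded. Both vectors $r(\cdot)$ on the right have coordinates in $\cB(A)$. There is a trace-preserving automorphism of $\cN$, and hence of $\cB$, which fixes $A$ and sends $t$ to $-t$. Applying it to each coordinate changes the sign of the first term and preserves $\Lambda$. Taking the sum and the difference, we see that $[\Phi a]$ and $[u\Phi(a)u^{-1}]$ are $\Lambda$-bounded. By Lemma~\ref{l:conj} so is $[u]$, and therefore so is $[\Phi t]$.

In both cases the condition holds on a generating set of $F$, and so on all of $F$.
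\end{proof}

\begin{proposition}\label{p:poly}
A finitely generated subgroup $K\le\Out(F)$ with bounded orbits in $X(F)$ is virtually polycyclic.
\end{proposition}

\begin{proof}
We use induction on the rank. By Proposition~\ref{p:exp}, Theorem~\ref{t:BFH}(2) and Lemma~\ref{l:lift}, a finite index subgroup of $K$ is isomorphic to a tame subgroup $L\le\Aut_e$.

The image $L_A$ of $L$ in $\Aut(A)$ is virtually polycyclic. This is clear if $A$ is cyclic. Otherwise $L_A$ is tame, so its image in $\Out(A)$ is virtually polycyclic by induction, and the group $\{u\in A:\ad_u\in L_A\}$ is cyclic by Lemma~\ref{l:conj} and Corollary~\ref{c:cyclic}.

If $F=A*B$, the same applies to $B$, and $L$ embeds in $L_A\times L_B$. If $F=A*\langle t\rangle$, the kernel of $L\to L_A$ consists of maps $t\mapsto tu$. These elements $u$ form a subgroup of $A$ on which $[u]$ is $\Lambda$-bounded, so the kernel is cyclic by Corollary~\ref{c:cyclic}.
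\end{proof}

\subsection{Linear growth}

Call an automorphism $\Phi$ of a free group \emph{linear} if $|\Phi^k(g)|=O(k)$ as $k\to\infty$, for every $g$. If a positive power of $\Phi$ is linear, then so is $\Phi$.

\begin{lemma}\label{l:lin}
Let $\Psi$ and $\ad_u\Psi$ be linear automorphisms of a finitely generated free group $A$, where $u\in A$. Then $u_k=u\Psi(u)\cdots\Psi^{k-1}(u)$ has length $O(k)$.
\end{lemma}

\begin{proof}
This is clear if $A$ is cyclic. Otherwise choose $g,h\in A$ which do not commute. Since $(\ad_u\Psi)^k=\ad_{u_k}\Psi^k$, the elements $\Psi^k(g)$ and $\Psi^k(h)$ move the vertices $1$ and $u_k^{-1}$ of the Cayley tree by $O(k)$. So both vertices lie within $O(k)$ of both axes. The elements do not commute, so the overlap of their axes is at most the sum of their translation lengths, which is $O(k)$. Hence the two vertices are at distance $O(k)$.
\end{proof}

\begin{proposition}\label{p:lin}
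If $\Phi\in\Aut(F)$ generates a tame subgroup, then $\Phi$ is linear.
\end{proposition}

\begin{proof}
We use induction on the rank, the case of rank one being trivial. By Proposition~\ref{p:exp} and Theorem~\ref{t:BFH}(2), we may pass to a power and assume that $\Phi\in F\rtimes\Aut_e$ for a one-edge free splitting with tree $S$. Replacing $e$ by a translate, we may assume that either $\Phi$ fixes an endpoint of $e$, or $\Phi$ is hyperbolic and $e$ lies on its axis. Write $\Phi=\ad_w\Psi$ with $\Psi\in\Aut_e$, and $\Phi^k=\ad_{w_k}\Psi^k$. By Lemma~\ref{l:lift}, $\langle\Psi\rangle$ is tame.

We claim that $\Psi$ is linear. If $F=A*B$, this follows by applying the inductive hypothesis to $A$ and $B$. If $F=A*\langle t\rangle$ and $\Psi(t)=tu$, apply it to the invariant free factors $A$ and $tAt^{-1}$. This shows that $\Psi|_A$ and $\ad_u\Psi|_A$ are linear. Then $\Psi^k(t)=tu_k$ has length $O(k)$ by Lemma~\ref{l:lin}, proving the claim.

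Suppose that $\Phi$ fixes an endpoint of $e$. Its stabiliser in $F$ is a proper free factor which contains $w$ and is preserved by $\Phi$ and $\Psi$. Both restrictions are linear by induction. Lemma~\ref{l:lin} gives $|w_k|=O(k)$, so $\Phi$ is linear.

Now suppose that $\Phi$ is hyperbolic. Let $v$ be an endpoint of $e$, and let $\cE$ consist of all edges of $S$. The segments $\sigma_k=[v,\Phi^kv]=[v,w_kv]$ lie on the axis of $\Phi$, and their lengths tend to infinity. The family $[w_k]$ is $\Lambda$-bounded by Lemma~\ref{l:conj}, and $c(\sigma_k)$ is its image under a fixed linear map. By Lemma~\ref{l:PZ}, some $\sigma_k$ fails to be $P$-aperiodic for $P=\ell(\Phi)+2$.

So the axis of some $g\in F$ shares a segment of length at least $\ell(g)+\ell(\Phi)+1$ with the axis of $\Phi$. We may assume that they translate in the same direction. Then $g^{-1}\Phi^{-1}g\Phi$ fixes the first edge of the overlap. This commutator lies in $F$, so it is trivial. Thus $g$ and $\Phi$ commute and have the same axis. The automorphism $g^{-\ell(\Phi)}\Phi^{\ell(g)}$ fixes $e$, so it equals $\Psi^{\ell(g)}$. Hence $w_{k\ell(g)}=g^{k\ell(\Phi)}$ for all $k$, and $\Phi^{\ell(g)}$ is linear.
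\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{t:main}
A subgroup of $\Out(F_n)$ fixes a point of $X(F_n)$ if and only if it has a finite index subgroup generated by finitely many commuting Dehn twists. In particular, the elliptic elements are exactly the roots of Dehn twists, and there is no global fixed point.
\end{theorem}

\begin{proof}
Dehn twists have bounded orbits by Theorems~\ref{t:CL} and~\ref{t:fix}. So does a group generated by finitely many commuting Dehn twists, and so does any group containing this with finite index. Such a group fixes a point.

Conversely, suppose that $K$ fixes a point. By Proposition~\ref{p:poly} it contains no free group of rank two. By Theorem~\ref{t:BFH}(1) it has an abelian subgroup $\langle\phi_1,\dots,\phi_m\rangle$ of finite index. By Proposition~\ref{p:exp}, Theorem~\ref{t:BFH}(2) and Lemma~\ref{l:lift}, a positive power of each $\phi_i$ has a representative which generates a tame subgroup. This representative is linear by Proposition~\ref{p:lin}. By Theorem~\ref{t:BFH}(3), a further power is a Dehn twist. These powers generate a finite index subgroup of $K$.
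\end{proof}

\section{Translation lengths}\label{s:trans}

\subsection{$L^2$-torsion of mapping tori}

Let $\Phi$ represent $\phi$, and write $G_\phi=F\rtimes\langle t\rangle$ with $tgt^{-1}=\Phi(g)$. This group is $L^2$-acyclic, and
\[-\rho^{(2)}(G_\phi)=\log\det(t-J(\Phi)),\]
where $\det$ is the Fuglede--Kadison determinant over the von Neumann algebra of $G_\phi$; see \cite[Section 7.4]{Lu} and \cite{Cl1}.

An $m\times m$ matrix $\Theta$ over this algebra has a \emph{Brown measure} $\nu$. This is the measure of mass $m$ on the spectrum of $\Theta$ which is characterised by
\[\log\det(\zeta-\Theta)=\int\log|\zeta-\eta|\,d\nu(\eta)\qquad(\zeta\in\mathbb C).\]
Haagerup and Schultz \cite[Theorem 8.1]{HS} proved that $|\Theta^k|^{1/k}$ converges strongly to an operator whose spectral measure is the image of $\nu$ under $\eta\mapsto|\eta|$.

\begin{theorem}\label{t:torsion}
For every $\phi\in\Out(F_n)$ we have
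\[0\le-\rho^{(2)}(G_\phi)\le \tfrac14\sqrt{n-1}\,\|\phi\|,\]
and $\|\phi\|=0$ if and only if $\rho^{(2)}(G_\phi)=0$.
\end{theorem}

\begin{proof}
Let $\nu$ be the Brown measure of $\Theta=t^{-1}M(\Phi)$. It has mass $n-1$. We have $\Theta^k=t^{-k}M(\Phi^k)$, and the spectra of the operators $|\Theta^k|^{1/k}$ lie in a fixed compact subset of $(0,\infty)$. So \eqref{e:disp} and the Haagerup--Schultz theorem give
\begin{equation}\label{e:tl}
\|\phi\|=2\Big(\int(\log|\eta|)^2\,d\nu\Big)^{1/2}.
\end{equation}

Take $z$ as in \eqref{e:z}, and let $W$ be the matrix $V$ with the row $z$ added. It is invertible over $\cN$, because $x-\partial(x)z\in H\cap\cN^n=\cN^{n-1}V$ for every $x\in\cN^n$. As $\Phi_*z-z\in H$, we have
\[W\,t^{-1}J(\Phi)\,W^{-1}=t^{-1}\Phi(W)J(\Phi)W^{-1}=\begin{pmatrix}\Theta&0\\ *&t^{-1}\end{pmatrix}.\]
Since $\det(1-t^{-1})=1$, it follows that $-\rho^{(2)}(G_\phi)=\log\det(1-\Theta)$.

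For $|\omega|=1$ there is a trace-preserving automorphism which fixes $F$ and sends $t$ to $\omega t$. So $\nu$ is invariant under rotations, and Jensen's formula gives $\log\det(1-\Theta)=\int\log^+|\eta|\,d\nu$. The map $\Phi\mapsto\log\det M(\Phi)$ is a homomorphism from $\Aut(F)$ to $\mathbb R$. It is trivial, since $\Aut(F)$ has finite abelianisation. Thus $\int\log|\eta|\,d\nu=0$, and
\begin{equation}\label{e:rho}
-\rho^{(2)}(G_\phi)=\frac12\int\big|\log|\eta|\big|\,d\nu.
\end{equation}
The theorem follows from \eqref{e:tl}, \eqref{e:rho} and the Cauchy--Schwarz inequality.
\end{proof}

Dehn twists have bounded orbits, so we obtain an analogue of the bound on volumes under Dehn surgery.

\begin{corollary}
Let $\psi\in\Out(F_n)$ and let $\phi_1,\dots,\phi_m$ be Dehn twists. The $L^2$-torsion of the mapping torus of $\psi\phi_1^{k_1}\cdots\phi_m^{k_m}$ is bounded independently of $k_1,\dots,k_m$. \qed
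\end{corollary}

\begin{remark}\label{r:par}
The $L^2$-torsion vanishes when $\phi$ has polynomial growth \cite{Cl1}. So an element whose growth is polynomial but not linear has translation length zero and no fixed point. Such elements exist for all $n\ge3$.
\end{remark}

\subsection{Connection to the Weil--Petersson metric}

Let $\Sigma$ be an orientable punctured surface with $\pi_1\Sigma=F$. We exclude the thrice-punctured sphere, whose Teichm\"uller space is a point. Let $d_{\mathbf P}$ be the metric on the pants graph, and fix a pants decomposition $\Pi$. We use the following results, in which all constants may depend on $\Sigma$.

\begin{itemize}
\item The pants graph is coarsely equivariantly quasi-isometric to Teichm\"uller space with the Weil--Petersson metric \cite{Br1}.
\item If $h$ is pseudo-Anosov, the volume $\vol(h)$ of its mapping torus is comparable to its Weil--Petersson translation length \cite{Br2}, and $-\rho^{(2)}(G_h)=\vol(h)/6\pi$ \cite{LS}.
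\item The curve graph is hyperbolic, and its loxodromic mapping classes are the pseudo-Anosov ones \cite{MM1}.
\item A geodesic in the curve graph, all of whose vertices cut a proper subsurface $Y$, has uniformly bounded projection to $Y$. For every sufficiently large threshold, $d_{\mathbf P}$ agrees up to multiplicative and additive constants with the sum of those projection distances $d_Y$ which exceed the threshold. Here $Y$ runs over the non-annular subsurfaces, including $\Sigma$ \cite{MM2}.
\end{itemize}

The next lemma is a version of the familiar trick of making an isometry loxodromic by a bounded perturbation; compare \cite[Lemma 2.14]{Ya}.

\begin{lemma}\label{l:pert}
There are a finite set $\Omega\subset\Mod(\Sigma)$ and a constant $\kappa$ such that, for each $g\in\Mod(\Sigma)$, some $h\in g\Omega$ is pseudo-Anosov and satisfies
\[\lim_{k\to\infty}\tfrac1k\,d_{\mathbf P}(\Pi,h^k\Pi)\ge\kappa^{-1}d_{\mathbf P}(\Pi,g\Pi)-\kappa.\]
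\end{lemma}

\begin{proof}
Fix a curve $\alpha$ of $\Pi$ and three independent pseudo-Anosov elements $f_1,f_2,f_3$. By hyperbolicity there is a constant $\kappa_0$ with the following property. For every curve $\beta$ and integer $N\ne0$, the Gromov product $(\beta\,|\,f_i^N\alpha)_\alpha$ exceeds $\kappa_0$ for at most one $i$. Take $R$ large in terms of $\kappa_0$ and the hyperbolicity constant, and fix $N$ with $d_\Sigma(\alpha,f_i^N\alpha)\ge R+2\kappa_0$ for each $i$. For every $g$, some $f\in\{f_1^N,f_2^N,f_3^N\}$ satisfies
\[(g^{-1}\alpha\,|\,f\alpha)_\alpha\le\kappa_0\quad\text{and}\quad(g\alpha\,|\,f^{-1}\alpha)_\alpha\le\kappa_0.\]
Replacing $g$ by $gf$ changes $d_{\mathbf P}(\Pi,g\Pi)$ by a bounded amount, and ensures that $d_\Sigma(\alpha,g\alpha)\ge R$. Choose $f$ again for this new $g$, and put $h=gf$.

In the sequence $\dots,h^i\alpha,h^ig\alpha,h^{i+1}\alpha,\dots$ consecutive terms are at distance at least $R$, and the Gromov product at each term is at most $\kappa_0$. So the geodesics joining consecutive terms form a quasigeodesic, with constants independent of $g$ and of $R$. In particular $h$ is pseudo-Anosov, and its stable translation length on the curve graph is comparable to $d_\Sigma(\alpha,g\alpha)$.

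Let $Y$ be a proper non-annular subsurface with $d_Y(\Pi,g\Pi)>\theta$, where $\theta$ is large. Then $\partial Y$ lies within distance $2$ of $[\alpha,g\alpha]$. For $i,j\ge1$, the geodesics $[h^{-i}\alpha,f^{-1}\alpha]$ and $[h\alpha,h^j\alpha]$ are far from $[\alpha,g\alpha]$ by the choice of $R$, so they have bounded projections to $Y$. The distances $d_Y(f^{-1}\Pi,\Pi)$ and $d_Y(g\Pi,h\Pi)$ are uniformly bounded too, as there are only three choices of $f$. Taking $\theta$ large, independently of $g$, we get
\[d_{h^iY}(\Pi,h^k\Pi)=d_Y(h^{-i}\Pi,h^{k-i}\Pi)\ge\tfrac12d_Y(\Pi,g\Pi)\qquad(0\le i<k).\]
The segments $h^i[\alpha,g\alpha]$ are far apart, so distinct pairs $(i,Y)$ give distinct subsurfaces $h^iY$. Now apply the distance formula to $d_{\mathbf P}(\Pi,h^k\Pi)$ with threshold $\theta/2$, and to $d_{\mathbf P}(\Pi,g\Pi)$ with threshold $\theta$.
\end{proof}

\begin{theorem}\label{t:wp}
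Let $\Sigma$ be an orientable punctured surface with $\pi_1\Sigma\cong F_n$. Then the Teichm\"uller space of $\Sigma$, with the Weil--Petersson metric, has a coarsely $\Mod(\Sigma)$-equivariant quasi-isometric embedding into $X(F_n)$.
\end{theorem}

\begin{proof}
The stabiliser of a pants decomposition is virtually generated by commuting Dehn twists, so it fixes a point of $X(F)$. Hence there is an equivariant map from the vertices of the pants graph to $X(F)$. It is Lipschitz, as there are finitely many orbits of edges.

There are finitely many orbits of vertices, so it remains to bound $d(p,gp)$ from below in terms of $d_{\mathbf P}(\Pi,g\Pi)$. Take $h\in g\Omega$ as in Lemma~\ref{l:pert}. By Theorem~\ref{t:torsion},
\[d(p,gp)+\max_{f\in\Omega}d(p,fp)\ \ge\ \|h\|\ \ge\ \frac{2\vol(h)}{3\pi\sqrt{n-1}}.\]
By Brock's theorems, $\vol(h)$ is comparable to the stable translation length of $h$ on the pants graph. The lemma now gives the required bound.
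\end{proof}

\end{document}
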